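\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathbf{e}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{A convex integration scheme for the nonlinear Schr\"odinger equation\\ with integrable nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the equation $i\partial_t u+\Delta u=\pm|u|^{p-1}u$ has nonzero distributional solutions with compact support in space and time. They belong to $C_t(L^p_x\cap H^{(p-2)/(p-1)}_x)$, so the nonlinearity is an integrable function at every time. The result holds for both signs. It covers the quintic equation in dimension $d\ge3$, the cubic equation for $d\geq5$, and the case $p=2$ for $d\ge7$, where it disproves unconditional uniqueness in $L^2$. Earlier constructions of nonunique solutions rely on a generalized meaning of the nonlinearity. The proof cancels the error on time average, by repeated collisions of fast wave packets.
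\end{abstract}

\noindent\textbf{MSC:} 35A02; 35Q55; 35D30.\\
\noindent\textbf{Keywords:} Nonlinear Schr\"odinger equation; Weak solutions; Unconditional uniqueness; Convex integration; Nonuniqueness.

\section{Introduction}

In \cite{Kato95}, Kato began the study of unconditional uniqueness for the nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
i\partial_t u+\Delta u=f(u),\qquad f(z):=\sigma|z|^{p-1}z,\qquad \sigma\in\{1,-1\}.
\end{equation}
Here $u$ is a complex function on $[0,1]\times\R^d$, and $\sigma=1$ is the defocusing case. The question is whether the initial datum determines the solution when no auxiliary space-time bound is imposed. The equation makes sense as soon as $u\in L^p_{\rm loc}$. We call \emph{weak solution} a function in $C([0,1],L^p(\R^d))$ that satisfies \eqref{NLS} in the sense of distributions.

Many positive answers are known in $C_tH^s_x$ when $s$ is at least the scaling exponent $\frac d2-\frac2{p-1}$; see \cite{Kato95,FPT,GKO,HS}. For instance, the quintic equation on $\R^3$ has unique solutions in $C_t\dot H^1_x$ \cite{CKSTT08}. Below the scaling exponent there is norm inflation \cite{CCT}, but this does not provide two solutions with the same datum.

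The known negative answers use a weaker notion of solution. Christ \cite{Christ} found nonzero solutions of the periodic cubic equation in $C_tH^s_x$, $s<0$, that start from zero. Their nonlinearity is defined as a limit of Fourier truncations. More recently, the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DLS}, in its intermittent form \cite{BV,MS}, has been applied to dispersive equations. It gives nonunique \emph{singular} solutions of the generalized KdV equations \cite{GMPR}, of the KP equations \cite{Radu}, and of the cubic Schr\"odinger equation on the circle \cite{Peng}. These are again solutions for which the nonlinearity needs a special definition. See also \cite{QZ} for a quadratic wave equation. Peng \cite{Peng} points out what obstructs a standard scheme for \eqref{NLS}: the error produced by the Laplacian is too large in $L^1$. To our knowledge, it has remained open whether a weak solution of \eqref{NLS} with zero datum must vanish, for any $d$ and $p$ for which the sign is defocusing.

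We show that it need not. The tool comes from transport theory. M.~Colombo, R.~Colombo and Kumar \cite{CCK}, building on work of Bru\`e, M.~Colombo and Kumar \cite{BCK}, passed a scaling barrier for the continuity equation by cancelling the error only on time average. Their perturbation consists of fast projectiles, whose closed orbits have direction $(1,\lambda^{-1},\lambda^{-2},\dots)$ and recover the uniform distribution. They call this \emph{path periodicity}. We apply it to the points where wave packets collide. We assume that
\begin{equation}\label{range}
p>\tfrac{13}{3}\ \text{ if } d\in\{3,4\},\qquad p\ge3\ \text{ if } d=5,\qquad p>2\ \text{ if } d=6,\qquad p\ge2\ \text{ if } d\ge7,
\end{equation}
and we set $s:=\frac{p-2}{p-1}$ from now on.

\begin{thm}\label{thm_main}
Assume \eqref{range} and let $\sigma\in\{1,-1\}$. Let $\bar u$ be a smooth compactly supported function on $[0,1]\times\R^d$, let $1\le q<p$ and let $\epsilon>0$. Then \eqref{NLS} has a weak solution $u\in C([0,1],L^p\cap H^s(\R^d))$, supported in the $\epsilon$-neighborhood of $\supp\bar u$, such that
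\[
u(0)=\bar u(0),\qquad u(1)=\bar u(1),\qquad \max_{t\in[0,1]}\|u(t)-\bar u(t)\|_{L^q}<\epsilon .
\]
\end{thm}

\noindent Varying $\bar u(1)$, we see that every datum in $C_c^\infty$ has infinitely many weak solutions. Taking $\bar u\neq0$ with $\bar u(0)=\bar u(1)=0$, we get nonzero solutions with compact support in $\R\times\R^d$. Their support can be placed in any ball, so they also live on the torus. If $p>2$, the choice $q=2$ shows that the mass can approximate any continuous nonnegative profile. In particular, uniqueness fails for both signs in the following cases:
\begin{itemize}
\item the quintic equation on $\R^3$, in $C_t(L^5_x\cap H^{3/4}_x)$;
\item the cubic equation on $\R^d$, $d\ge5$, in $C_t(L^3_x\cap H^{1/2}_x)$;
\item the equation $i\partial_tu+\Delta u=\sigma|u|u$ on $\R^d$, $d\ge7$, in $C_tL^2_x$.
\end{itemize}
Remark \ref{rmk_rough} treats rough data, and Remark \ref{rmk_focusing} adds the focusing cubic equation on $\R^4$.

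The space $L^p$ cannot be replaced by $L^{p+1}$. Indeed, mollification shows that solutions in $C_tL^2_x\cap L^{p+1}_{t,x}$ conserve mass. Thus our theorem does not decide whether the finite energy weak solutions of Ginibre and Velo \cite{GV} are unique in the energy-supercritical range. We also leave open two other questions. Does flexibility hold in $C_tL^q_x$ for all $q<p+1$? Does it hold for the defocusing cubic equation in dimension four?

\paragraph{Outline of the proof.}
Write
\[
\cL:=i\partial_t+\Delta,\qquad \cN(u):=\cL u-f(u),
\]
and let $\Gamma$ be the Newtonian kernel, with $\Delta\Gamma=\delta_0$. We construct approximate solutions $u_k$ whose errors $\cN(u_k)$ tend to zero in $C_tL^1_x$. The inductive step rests on a single building block. This is a time-periodic function $W$ such that
\begin{equation}\label{goal}
W\approx Q\,\Gamma\quad\text{at spatial infinity},\qquad \|\cN(W)\|_{C_tL^1_x}\le|Q|/8,\qquad Q\ne0 .
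\end{equation}
Seen from far away, $W$ is a point charge that costs less than it delivers. We place small copies of $W$ on a fine lattice, much as in the homogenization problem of Cioranescu and Murat \cite{CM}, and tune their charges to cancel the old error.

In the defocusing case no time-independent function satisfies \eqref{goal}, since Kato's inequality \cite{Kato72} then gives $|Q|\le\|\cN(W)\|_{L^1}$. We produce the charge with $n+1$ families of fast wave packets of amplitude about one, where $n\in\{2,3\}$. When packets of all the families meet, they force the zero frequency through a resonance. Resonances of this kind are familiar from \cite{CKSTT10,CDS}. Creating and removing a packet costs its $L^1$ norm, so each packet must take part in many collisions. On the other hand, the zero frequency does not move. A fixed point of space must see far fewer collisions, or the wave generated there would react on the packets.

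We meet both demands by arranging the packets as in the extremal examples for the Loomis--Whitney inequality \cite{LW}. For a large integer $\lambda$, the packets fill a fraction $\lambda^{-n}$ of the region where they live, and each of them is in collision for a fraction $\lambda^{-1}$ of its life. By path periodicity, every fixed point is hit for a fraction exactly $\lambda^{-n-1}$ of the time. Over a lifetime $G\lambda$, the output therefore exceeds the cost by the factor $G$, while the zero frequency only reaches the amplitude $G\lambda^{-n}$. We repeat this burst periodically, with long pauses. A second time average then turns the bursts into a static charge.

The paper is organized as follows. Section \ref{sec_pert} states the inductive step and derives Theorem \ref{thm_main} from it. Section \ref{sec_lemmas} contains the lemmas on path periodicity, resonances and potentials. The building block is defined in Section \ref{sec_constr}. In Section \ref{sec_est} we estimate it and prove the inductive step.

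\section{The perturbation theorem}\label{sec_pert}

We work with the following approximate solutions.

\begin{defn}
For $\eta>0$, let $\mathscr A(\eta)$ be the set of bounded, compactly supported functions $u\in C([0,1],H^1(\R^d))$ with these properties:
\begin{itemize}
\item[(i)] the distribution $R:=\cN(u)$ is a continuous function on $[0,1]\times\R^d$, and $R(0)=R(1)=0$;
\item[(ii)] $\|R\|_{C_tL^1_x}\le\eta$.
\end{itemize}
\end{defn}

\begin{thm}\label{thm_pert}
Assume \eqref{range}. There is $M=M(d,p)$ such that the following holds. Given $u\in\mathscr A(\eta)$, $q\in[1,p)$ and $\epsilon\in(0,1)$, there is $z\in C_c^\infty((0,1)\times\R^d)$, supported in the $\epsilon$-neighborhood of $\supp u$, such that $u+z\in\mathscr A(\eta/2)$ and
\[
\|z\|_{C_tL^p_x}^p+\|z\|_{C_tH^s_x}^2\le M\eta,\qquad \|z\|_{C_tL^q_x}\le\epsilon .
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm_main}]
We may assume $\epsilon<1$. We first correct $\bar u$ near the endpoints. The function $\bar R:=\cN(\bar u)$ is $C^1$ and compactly supported. Let $\varphi_\delta$ be a standard spatial mollifier at scale $\delta$, and let $\beta_0\in C_c^\infty((-1,1))$ equal $1$ near zero. For small $\tau>0$ set
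\[
z^0(t):=it\,\beta_0(t/\tau)\,\bar R(0)*\varphi_{\sqrt t}.
\]
As $t\to0$ we have $z^0=O(t)$, $\Delta z^0=O(\sqrt t)$ and $i\partial_tz^0=-\bar R(0)+O(\sqrt t)$, uniformly in $x$. Hence $\cN(\bar u+z^0)$ tends to zero uniformly as $t\to0$. We add a similar term at $t=1$ and take $\tau$ small. This gives $u_0\in\mathscr A(\eta)$, for some $\eta>0$, with the same endpoint values as $\bar u$. It is supported in the $\epsilon/4$-neighborhood of $\supp\bar u$, and $\|u_0-\bar u\|_{C_tL^q_x}<\epsilon/4$.

Theorem \ref{thm_pert}, applied repeatedly with $2^{-k-2}\epsilon$ in place of $\epsilon$, gives $u_{k+1}=u_k+z_k\in\mathscr A(2^{-k-1}\eta)$. The norms of $z_k$ in $C_t(L^p_x\cap H^s_x)$ decay geometrically, so $u_k$ converges to some $u$ in this space. Then $f(u_k)\to f(u)$ in $C_tL^1_x$. Since $\cN(u_k)\to0$ in $C_tL^1_x$, the limit is a weak solution. The remaining properties follow by summing those of the $z_k$.
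\end{proof}

\begin{rmk}\label{rmk_rough}
By scaling, Theorem \ref{thm_main} holds on any compact time interval. Let $g\in L^q(\R^d)$ with $1\le q<p$, and take $g_j\in C_c^\infty$ converging to $g$ in $L^q$. On $[2^{-j-1},2^{-j}]$, apply the theorem to the segment from $g_{j+1}$ to $g_j$, with $\epsilon=2^{-j}$. The pieces join to a distributional solution on $(0,1)\times\R^d$. It belongs to $C([0,1],L^q)\cap C((0,1],L^p\cap H^s)$ and has datum $g$. Since $g_0$ is arbitrary, there are infinitely many such solutions. For $p>2$ this applies to every datum in $L^2$.
\end{rmk}

\section{The fundamental lemmas}\label{sec_lemmas}

Throughout, $n\in\{2,3\}$. Constants in $\lesssim$ depend only on $d$ and $p$.

\paragraph{Path periodicity.}
Let $\lambda\ge2$ be an integer and let $r\ge2$. For $l=0,\dots,n$, let $I_l$ be the indicator function of
\[
[0,r\lambda^l)+r\lambda^{l+1}\Z .
\]
We call these intervals the \emph{teeth}. Fix a smooth probability density $\varphi$ supported in $(-1,1)$, and define the \emph{combs} $\mathsf c_l:=I_l*\varphi$. They take values in $[0,1]$, and their derivatives are bounded independently of $r$ and $\lambda$. They have the common period
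\[
L:=r\lambda^{n+1}.
\]
Measure each variable in units of the period of its comb. Then $\tau\mapsto(\tau+a_0,\dots,\tau+a_n)$ is a closed orbit in $\mathbb T^{n+1}$ with direction $(1,\lambda^{-1},\dots,\lambda^{-n})$. The next lemma is an exact version of \cite[Lemma 3.2]{CCK} for a cube of side $\lambda^{-1}$.

\begin{lem}\label{lem_path}
For every $a\in\R^{n+1}$ we have $\displaystyle\int_0^L\prod_{l=0}^n\mathsf c_l(\tau+a_l)\,d\tau=r=\lambda^{-n-1}L$.
\end{lem}
\begin{proof}
The function $J_k(\tau):=\prod_{l\le k}I_l(\tau+a_l)$ has period $r\lambda^{k+1}$. The integral of $J_k$ over a period equals the integral of $J_{k-1}$ over one translated tooth of $I_k$. That tooth has length $r\lambda^k$, which is the period of $J_{k-1}$. So all these integrals equal the one for $J_0$, which is $r$. This proves the identity with $I_l$ in place of $\mathsf c_l$, for every $a$. It remains to convolve with $\varphi$ in each variable $a_l$.
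\end{proof}

\paragraph{Resonant waves.}
In $\Z^n$, let $\nu^0:=0$, let $\nu^1,\dots,\nu^n$ be the standard basis, and let $\one:=(1,\dots,1)$. Denote by $\mathcal Z$ the set of all other points of $\Z^n$.

\begin{lem}\label{lem_res}
There is a basis $\e_1,\dots,\e_n$ of $\R^n$ such that
\[
D(\nu):=\Big|\sum_j\nu_j\e_j\Big|^2-\sum_j\nu_j|\e_j|^2
\]
vanishes at $\nu^0,\dots,\nu^n$ and $\one$, while $|D|\ge1/50$ on $\mathcal Z$.
\end{lem}
\begin{proof}
For unit vectors, $D(\nu)=\sum_j\nu_j(\nu_j-1)+2\sum_{i<j}\nu_i\nu_j\,\e_i\cdot\e_j$. If $n=2$, an orthonormal basis works. If $n=3$, take unit vectors with
\[
\e_1\cdot\e_2=\e_1\cdot\e_3=\tfrac1{100},\qquad \e_2\cdot\e_3=-\tfrac1{50}.
\]
The claim is clear on $\{0,1\}^3$. Elsewhere, put $N:=\max_j|\nu_j|\ge1$. The first sum is at least $N^2/2$, and the second term is at most $8N^2/100$ in modulus.
\end{proof}

We identify $\R^n$ with $\R^n\times\{0\}\subset\R^d$. For $K\ge1$ and $\nu\in\Z^n$, set
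\[
k_\nu:=\sum_{j=1}^n(\nu_j-1)\e_j,\qquad \theta_\nu:=Kk_\nu\cdot x-K^2\big(|k_\nu|^2-D(\nu)\big)t,\qquad X_\nu:=\partial_t+2Kk_\nu\cdot\nabla .
\]
The phase $\theta_\nu$ is an affine function of $\nu$, and $\theta_\one=0$. For every smooth $A$,
\begin{equation}\label{conj}
\cL(Ae^{i\theta_\nu})=\big(-K^2D(\nu)A+iX_\nu A+\Delta A\big)e^{i\theta_\nu}.
\end{equation}
A subscript $j\in\{0,\dots,n\}$ will stand for the subscript $\nu^j$. Up to multiples, the only linear relation among $k_0,\dots,k_n$ is $k_1+\dots+k_n=(n-1)k_0$. Hence any $n$ of them form a basis of $\R^n$, and there are $\xi_0,\dots,\xi_n\in\R^n$ with $1+2\xi_l\cdot k_j=0$ for $j\ne l$. The same relation gives
\begin{equation}\label{dual}
X_j(Kt+\xi_l\cdot x)=\alpha_jK\delta_{jl},\qquad \alpha_0=-\tfrac1{n-1},\quad \alpha_1=\dots=\alpha_n=1 .
\end{equation}
The next lemma shows that the $n+1$ waves $e^{i\theta_j}$ do force the zero frequency.

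\begin{lem}\label{lem_coeff}
Let $p\ge2$, with $p\ne3$ if $n=3$. There is $b\in(0,1/n)$ such that the coefficients in
\[
f\Big(1+b\sum_{j=1}^ne^{i\phi_j}\Big)=\sum_{\nu\in\Z^n}c_\nu e^{i\nu\cdot\phi}
\]
are real and rapidly decreasing, and $c_\one\neq0$.
\end{lem}
\begin{proof}
Put $z:=b\sum_je^{i\phi_j}$, so that $|z|<1$. The left-hand side is $\sigma(1+z)^{\frac{p+1}2}(1+\bar z)^{\frac{p-1}2}$. It is smooth in $\phi$, and it is conjugated when $\phi$ changes sign. This gives the first two claims. The binomial expansion gives
\[
c_\one=\sigma\,n!\binom{(p+1)/2}{n}b^n+O(b^{n+2}),
\]
and the binomial coefficient is nonzero under our assumption.
\end{proof}

\paragraph{Potentials of flat boxes.}
The last lemma will control the field of the charge that we produce.

\begin{lem}\label{lem_pot}
Let $3\le m\le d$, $p\ge\frac m{m-2}$ and $p>\frac d{d-2}$. Let $0<h\le\rho$ and $B:=[0,\rho]^{d-m}\times[0,h]^m$. If $|g|\le\mathbf 1_B$, then
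\[
\|\Gamma*g\|_{L^\infty}\lesssim h^2,\qquad \|\Gamma*g\|_{L^p}^p\lesssim h^{2p}|B|\log(2+\rho/h).
\]
\end{lem}
\begin{proof}
Write $x=(x',x'')$ with $x''\in\R^m$. Integrating $|\Gamma|$ over all of $\R^{d-m}$, we get
\[
|\Gamma*g(x)|\lesssim\int_{[0,h]^m}|x''-y|^{2-m}\,dy\lesssim h^2(1+|x''|/h)^{2-m}.
\]
This proves the first bound. Since $p(m-2)\ge m$, it also proves the second one on the ball $|x|\le2d\rho$. Outside this ball $|\Gamma*g|\lesssim|B||x|^{2-d}$. The contribution of that region is at most a constant times
\[
|B|^p\rho^{d-p(d-2)}=h^{2p}|B|(\rho/h)^{m-p(m-2)}\le h^{2p}|B|.\qedhere
\]
\end{proof}

\section{Construction of the building block}\label{sec_constr}

We call \emph{building block of charge $Q$} a smooth function $W:\R\times\R^d\to\mathbb C$, periodic in time, such that for some constant $C_W$
\begin{equation}\label{tail}
|W-Q\Gamma|+|x|\,|\nabla(W-Q\Gamma)|\le C_W|x|^{1-d}\qquad\text{for }|x|\ge1 .
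\end{equation}
This section sets up the proof of the following statement, which is completed in Section \ref{sec_est}.

\begin{prop}\label{prop_block}
Assume \eqref{range}. There is a building block $W$ of charge $Q\neq0$ with $\|\cN(W)\|_{C_tL^1_x}\le|Q|/8$.
\end{prop}

\paragraph{The parameters.}
We will choose first a large number $G$ and then a large integer $\lambda\ge G$. The width $r$ of the smallest teeth, the lifetime $T$, the frequency $K$ and the length $\rho$ of the flight are
\[
r=T:=G\lambda,\qquad K:=G\lambda^{n+1},\qquad \rho:=KT .
\]
The numbers $n$, $m$ and $h$ depend on the case:
\begin{equation}\label{cases}
(n,m,h):=\begin{cases}
(3,\,d,\,\rho)&\text{if }d\in\{3,4\},\\
(2,\,d-2,\,r)&\text{if }d\ge5\text{ and }p>2,\\
(3,\,d-3,\,r)&\text{if }d\ge7\text{ and }p=2.
\end{cases}
\end{equation}
By \eqref{range}, Lemmas \ref{lem_coeff} and \ref{lem_pot} apply in each case. The quantity $h^2\lambda^{-n(p-1)}$ equals $G^4\lambda^{13-3p}$, $G^2\lambda^{4-2p}$ and $G^2\lambda^{-1}$, respectively. Therefore
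\begin{equation}\label{key}
h^2\lambda^{-n(p-1)}\log\lambda\to0\qquad\text{as }\lambda\to\infty\text{ with }G\text{ fixed}.
\end{equation}
The period of $W$ will be $P:=h^2/G^2\ge\lambda^2\ge T$.

The packets live in $\mathcal D:=[0,T]\times B$, with $B$ as in Lemma \ref{lem_pot}. The first $n$ sides of $B$ have length $\rho$, and all sides of $\mathcal D$ have length at least $r$. Let $\mathcal D'\subset\mathcal D$ be the boundary layer of thickness one. Let $\zeta=\zeta_1(t)\zeta_2(x)$ be a product of one-dimensional cutoffs with values in $[0,1]$ and bounded derivatives. We take it supported in the interior of $\mathcal D$ and equal to $1$ on $\mathcal D\setminus\mathcal D'$. Since $k_j\in\R^n\times\{0\}$,
\begin{equation}\label{window}
|\mathcal D'|\lesssim\frac{|\mathcal D|}r,\qquad \iint|X_j\zeta|\lesssim\Big(\frac1T+\frac K\rho\Big)|\mathcal D|\lesssim\frac{|\mathcal D|}r .
\end{equation}

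\paragraph{The projectiles.}
Given a shift $a\in[0,L]^{n+1}$, to be chosen in Section \ref{sec_est}, define
\[
y_l:=Kt+\xi_l\cdot x+a_l,\qquad \chi_l:=\mathsf c_l(y_l),\qquad \chi^j:=\prod_{l\ne j}\chi_l,\qquad \Xi:=\prod_{l=0}^n\chi_l .
\]
The function $\chi^j$ is the envelope of the $j$-th family, and $\Xi$ marks the collisions. By \eqref{dual} we have $X_j\chi^j=0$, so each envelope travels at the group velocity of its wave.

The amplitudes are $b_0:=1$ and $b_1=\dots=b_n:=b$, with $b$ from Lemma \ref{lem_coeff}. A packet feels one real potential when it is alone and another when it is in collision. Both are described by
\[
V_j:=b_j^{-1}\big[(1-\chi_j)f(b_j)+\chi_jc_j\big],
\]
which is a function of $y_j$ only. Let $\Phi_j$ be a real function of $y_j$ with $\Phi_j'=-V_j/(\alpha_jK)$, and set
\[
\varphi_0:=\Phi_0+\frac1{n-1}\sum_{l=1}^n\Phi_l,\qquad \varphi_1:=\Phi_1+(n-1)\Phi_0,\qquad \varphi_j:=\Phi_j\quad(j\ge2).
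\]
By \eqref{dual},
\begin{equation}\label{phases}
X_j\varphi_j=-V_j,\qquad \sum_{j=1}^n\varphi_j=(n-1)\varphi_0,\qquad |\partial_t\varphi_j|\lesssim1,\qquad |\nabla\varphi_j|+|\nabla^2\varphi_j|\lesssim K^{-1}.
\end{equation}
The corrected phases
\[
\Theta_\nu:=\theta_\nu+\varphi_0+\sum_{j=1}^n\nu_j(\varphi_j-\varphi_0)
\]
are still affine in $\nu$. They satisfy $\Theta_j=\theta_j+\varphi_j$ and $\Theta_\one=0$. The last identity means that all collisions force the zero frequency with the same phase. The principal part of the building block is
\[
w:=\sum_{j=0}^nw_j,\qquad w_j:=b_j\,\zeta\,\chi^je^{i\Theta_j}.
\]
We will compare $f(w)$ with
\[
H:=\sum_{j=0}^nV_jw_j+\zeta\,\Xi\sum_{\nu\in\mathcal Z}c_\nu e^{i\Theta_\nu}+c_\one\zeta\,\Xi .
\]

\begin{lem}\label{lem_H}
We have $f(w)=H$ at every point where $\zeta,\chi_0,\dots,\chi_n$ all belong to $\{0,1\}$.
\end{lem}
\begin{proof}
Both sides vanish if $\zeta=0$ or if two of the $\chi_l$ vanish. So let $\zeta=1$. If only $\chi_j$ vanishes, then $w=b_je^{i\Theta_j}$, and both sides equal $f(b_j)e^{i\Theta_j}$. If no $\chi_l$ vanishes, then
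\[
w=e^{i\Theta_0}\Big(1+b\sum_{j=1}^ne^{i(\Theta_j-\Theta_0)}\Big).
\]
By Lemma \ref{lem_coeff}, $f(w)=\sum_\nu c_\nu e^{i\Theta_\nu}$. This equals $H$, because $b_jV_j=c_j$ and $\Theta_\one=0$.
\end{proof}

\paragraph{The correctors.}
The first sum in $H$ is absorbed by the phases. The second one is not resonant, and we balance it with
\[
v_1:=-K^{-2}\zeta\,\Xi\sum_{\nu\in\mathcal Z}\frac{c_\nu}{D(\nu)}e^{i\Theta_\nu}.
\]
Next we replace $\Xi$ by its time average. Set
\[
v_2:=-ic_\one\zeta Y,\qquad Y(t,x):=\int_0^t\big(\Xi(t',x)-\lambda^{-n-1}\big)\,dt' .
\]
By Lemma \ref{lem_path}, for every $x$ the function $Y(\cdot,x)$ has period $L/K$. Consequently
\begin{equation}\label{Y}
|Y|\le\frac rK=\lambda^{-n},\qquad |\nabla^kY(t,x)|\le\int_0^{L/K}|\nabla^k\Xi(t',x)|\,dt'\quad(k=1,2).
\end{equation}

The functions $w$, $v_1$, $v_2$, $H$ and $\zeta$ are supported in $0<t<T$. We extend them $P$-periodically in time. The source that remains is $c_\one\lambda^{-n-1}\zeta$. Let $B'\subset B$ be the boundary layer of thickness $h/G\ge1$, so that $|B'|\lesssim|B|/G$. Choose $\tilde\zeta\in C_c^\infty(B)$ with values in $[0,1]$, equal to $1$ on $B\setminus B'$, and with $|\nabla^2\tilde\zeta|\lesssim G^2/h^2=1/P$. Let $\langle\zeta_1\rangle\le T/P$ be the mean of $\zeta_1$ over a period. We balance the oscillating and the static part of the source with
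\[
v_3:=-ic_\one\lambda^{-n-1}\tilde\zeta\int_0^t\big(\zeta_1-\langle\zeta_1\rangle\big)\,dt',\qquad
v_4:=c_\one\lambda^{-n-1}\langle\zeta_1\rangle\,\Gamma*\tilde\zeta .
\]
Finally, let
\[
W^\circ:=w+v,\qquad v:=v_1+v_2+v_3+v_4 .
\]
Outside $B$ this function equals $v_4$. It is therefore a building block of period $P$ and charge
\begin{equation}\label{charge}
Q^\circ=c_\one\lambda^{-n-1}\langle\zeta_1\rangle\int\tilde\zeta\,dx .
\end{equation}

\paragraph{The error.}
From the definition of $H$ we obtain $\cN(W^\circ)=F_1+\dots+F_6$, where
\begin{align*}
F_1&:=H-f(w), & F_2&:=\sum_{j=0}^n(\cL w_j-V_jw_j),\\
F_3&:=\cL v_1-\zeta\,\Xi\sum_{\nu\in\mathcal Z}c_\nu e^{i\Theta_\nu}, & F_4&:=\cL v_2-c_\one\zeta\,(\Xi-\lambda^{-n-1}),\\
F_5&:=\cL(v_3+v_4)-c_\one\lambda^{-n-1}\zeta, & F_6&:=f(w)-f(w+v).
\end{align*}

\section{Estimates and proof of the perturbation theorem}\label{sec_est}

\paragraph{Averaging over the shifts.}
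Let $a$ be uniformly distributed in $[0,L]^{n+1}$, and write $\mathbb P$ and $\mathbb E$ for probability and expectation. We say that the $l$-th comb is \emph{active} at $(t,x)$ if $y_l$ is within distance one of a tooth of $I_l$. We say that it is \emph{on an edge} if $y_l$ is within distance one of an endpoint of a tooth. Away from its edges, $\chi_l$ is locally equal to $0$ or to $1$. Define three sets of points $(t,x)$:
\begin{itemize}
\item $\mathcal S$, where at least $n$ combs are active;
\item $\mathcal E\subset\mathcal S$, where in addition some comb is on an edge;
\item $\mathcal E'\subset\mathcal E$, where in addition all $n+1$ combs are active.
\end{itemize}
At a fixed point, the combs are independent. Each is active with probability at most $2/\lambda$, and on an edge with probability at most $4/(r\lambda)$. Hence, for every $(t,x)$,
\begin{equation}\label{prob}
\mathbb P\big((t,x)\in\mathcal S\big)\lesssim\lambda^{-n},\qquad
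\mathbb P\big((t,x)\in\mathcal E\big)\lesssim\frac{\lambda^{-n}}r,\qquad
\mathbb P\big((t,x)\in\mathcal E'\big)\lesssim\frac{\lambda^{-n-1}}r=\frac1L .
\end{equation}
We write $\|\cdot\|$ for the norm of $L^1([0,P]\times\R^d)$. All errors will be compared with the size of the output of one burst,
\[
\mathcal M:=\lambda^{-n-1}|\mathcal D|=G\lambda^{-n}|B| .
\]
For large $G$, formula \eqref{charge} and the choice of the parameters give
\begin{equation}\label{unit}
P|Q^\circ|\ge\frac{|c_\one|}2\mathcal M,\qquad \frac{\lambda^{-n}|\mathcal D|}r=\frac{|\mathcal D|}K=\frac{\mathcal M}G .
\end{equation}

\paragraph{Estimates on the error of the building block.} We treat the six terms in turn.

\medskip\noindent($F_1$). Both $H$ and $f(w)$ are bounded by a constant and vanish outside $\mathcal S\cap\mathcal D$. By Lemma \ref{lem_H}, they agree outside $(\mathcal E\cap\mathcal D)\cup(\mathcal S\cap\mathcal D')$. So \eqref{window}, \eqref{prob} and \eqref{unit} give $\mathbb E\|F_1\|\lesssim\mathcal M/G$.

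\medskip\noindent($F_2$). By \eqref{conj}, \eqref{phases} and $X_j\chi^j=0$,
\[
\cL w_j-V_jw_j=b_j\Big(i(X_j\zeta)\chi^je^{i\varphi_j}+\Delta\big(\zeta\chi^je^{i\varphi_j}\big)\Big)e^{i\theta_j}.
\]
This vanishes outside $\mathcal S\cap\mathcal D$. On that set its modulus is $\lesssim|X_j\zeta|+\mathbf 1_{\mathcal D'}+\mathbf 1_{\mathcal E}+K^{-1}$. The same three estimates give $\mathbb E\|F_2\|\lesssim\mathcal M/G$.

\medskip\noindent($F_3$). Apply \eqref{conj} to each term of $v_1$. The part containing $K^2D(\nu)$ cancels the sum in $F_3$. For $A_\nu:=\zeta\,\Xi\,e^{i(\Theta_\nu-\theta_\nu)}$ we have $|X_\nu A_\nu|+|\Delta A_\nu|\lesssim K(1+|\nu|)^2$. By Lemmas \ref{lem_res} and \ref{lem_coeff}, it follows that $|F_3|\lesssim K^{-1}\mathbf 1_{\mathcal D}$. Thus $\|F_3\|\lesssim\mathcal M/G$.

\medskip\noindent($F_4$). We have $F_4=c_\one\big(Y\partial_t\zeta-i\Delta(\zeta Y)\big)$. The spatial derivatives of $\Xi$ are bounded and vanish outside $\mathcal E'$. By \eqref{Y} and \eqref{prob}, $\mathbb E(|\nabla Y|+|\nabla^2Y|)\lesssim K^{-1}$ at every point. Therefore
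\[
\mathbb E\|F_4\|\lesssim\frac rK|\mathcal D'|+\frac{|\mathcal D|}K\lesssim\frac{\mathcal M}G .
\]

\noindent($F_5$). We have $F_5=c_\one\lambda^{-n-1}\zeta_1(\tilde\zeta-\zeta_2)+\Delta v_3$. Both terms are supported in $B'$, and $|\Delta v_3|\lesssim\lambda^{-n-1}T/P$. Hence $\|F_5\|\lesssim\lambda^{-n-1}T|B'|\lesssim\mathcal M/G$.

\medskip\noindent($F_6$). The correctors $v_1$, $v_2$, $v_3$ are supported in $B$. Up to constants they are bounded by $K^{-2}$, $\lambda^{-n}$ and $G\lambda^{-n}$. To $v_4$ we apply Lemma \ref{lem_pot}, noting that $\lambda^{-n-1}Th^2/P=G^3\lambda^{-n}$ and $\log(2+\rho/h)\lesssim\log\lambda$. For every $t$ and $a$ this gives
\[
\|v(t)\|_{L^\infty}\lesssim G^3\lambda^{-n},\qquad \|v(t)\|_{L^p}^p\lesssim(G^3\lambda^{-n})^p|B|\log\lambda .
\]
Since $|F_6|\lesssim|v|\mathbf 1_{\mathcal S\cap\mathcal D}+|v|^p$, we obtain
\[
\mathbb E\|F_6\|\lesssim G^3\lambda^{-2n}|\mathcal D|+P(G^3\lambda^{-n})^p|B|\log\lambda
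=\mathcal M\Big(G^3\lambda^{1-n}+G^{3p-3}h^2\lambda^{-n(p-1)}\log\lambda\Big).
\]
By \eqref{key} and $n\ge2$, the right-hand side is at most $\mathcal M/G$ once $\lambda$ is large in terms of $G$.

\medskip
In the rest of the section we use two elementary facts. First,
\begin{equation}\label{cross}
|f(z_1+z_2)-f(z_1)-f(z_2)|\lesssim|z_1|^{p-1}|z_2|+|z_1||z_2|^{p-1}.
\end{equation}
Second, by \eqref{tail} every building block satisfies, after enlarging $C_W$,
\begin{equation}\label{decay}
|W|+(1+|x|)|\nabla W|\le C_W(1+|x|)^{2-d}.
\end{equation}
The right-hand side of \eqref{decay} is in $L^p$, because $p>\frac d{d-2}$.

\begin{proof}[Proof of Proposition \ref{prop_block}]
We have shown that $\mathbb E\|\cN(W^\circ)\|\lesssim\mathcal M/G$. By \eqref{unit}, we can fix $G$, then $\lambda$, and then $a$, so that
\[
\frac1P\int_0^P\|\cN(W^\circ)(t)\|_{L^1}\,dt\le\frac{|Q^\circ|}{16}.
\]
To make this bound uniform in time, we let several copies work in turn. The integrand is continuous and periodic, so its Riemann sums converge uniformly. Hence for some $J$ and all $t$,
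\[
\sum_{j=1}^J\|\cN(W^\circ)(t+jP/J)\|_{L^1}\le\frac{J|Q^\circ|}{10}.
\]
For $x_0\in\R^d$, the function $W(t,x):=\sum_{j=1}^JW^\circ(t+jP/J,\,x-jx_0)$ is a building block of charge $Q=JQ^\circ$. By \eqref{cross} and \eqref{decay}, the difference between $\cN(W)$ and the sum of the errors of the copies tends to zero in $C_tL^1_x$ as $|x_0|\to\infty$. It suffices to take $|x_0|$ large.
\end{proof}

\paragraph{Truncation of the tail.}
Fix $W$ and $Q$ as in Proposition \ref{prop_block}. From now on constants may depend on them. Choose $\beta\in C_c^\infty(\{|x|<1/2\})$ with values in $[0,1]$ and equal to $1$ near the origin. Set
\[
\psi:=-2\nabla\beta\cdot\nabla\Gamma-\Gamma\Delta\beta,\qquad \beta_\Lambda:=\beta(\cdot/\Lambda),\qquad W_\Lambda:=\beta_\Lambda W .
\]
The function $\psi$ is smooth. Since $\Delta(\beta\Gamma)=\delta_0-\psi$, its integral is one. We have
\[
\cN(W_\Lambda)=\beta_\Lambda\cN(W)+2\nabla\beta_\Lambda\cdot\nabla W+W\Delta\beta_\Lambda+(\beta_\Lambda-\beta_\Lambda^p)f(W).
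\]
By \eqref{tail}, the two middle terms add up to $-Q\Lambda^{-d}\psi(\cdot/\Lambda)$, with an error $O(\Lambda^{-1})$ in $C_tL^1_x$. By \eqref{decay}, the last term tends to zero in $C_tL^1_x$. So for all large $\Lambda$,
\begin{equation}\label{trunc}
\big\|\cN(W_\Lambda)+Q\Lambda^{-d}\psi(\cdot/\Lambda)\big\|_{C_tL^1_x}\le|Q|/4 .
\end{equation}
Moreover, for $\Lambda\ge1$,
\begin{equation}\label{norms}
\|W_\Lambda\|_{C_tL^p_x}+\|W_\Lambda\|_{C_t\dot H^s_x}\lesssim1,\qquad \sup_t\int_{|x|\le\Lambda}\big(|W|+|x||\nabla W|\big)\,dx\lesssim\Lambda^2 .
\end{equation}
These bounds follow from \eqref{decay}. For the one in $\dot H^s$, split $W_\Lambda$ by a smooth dyadic partition of unity. By interpolation between $L^2$ and $\dot H^1$, the piece at distance $2^k$ has norm $\lesssim2^{k(2-d/2-s)}$. This is summable, since $s>2-\frac d2$ is equivalent to $p>\frac d{d-2}$.

\paragraph{Conclusion: proof of Theorem \ref{thm_pert}.}
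Put $\gamma:=d-\frac{2p}{p-1}\in(0,d)$. The rescaling $U\mapsto\mu^{2/(p-1)}U(\mu^2t,\mu x)$ multiplies each of the quantities
\[
\|\cN(U)\|_{C_tL^1_x},\qquad \|U\|_{C_tL^p_x}^p,\qquad \|U\|_{C_t\dot H^s_x}^2
\]
by the same factor $\mu^{-\gamma}$. This is the reason for the value of $s$.

\begin{proof}[Proof of Theorem \ref{thm_pert}]
Let $R:=\cN(u)$. Let $\Omega\subset\R^d$ be a ball containing the $1$-neighborhood of the spatial support of $u$. We will choose first a small threshold $\kappa>0$ and then a small lattice spacing $\ell>0$. The symbols $O$ and $o$ refer to $\ell\to0$. They are uniform in time and may depend on $u$ and $\kappa$.

Since $R$ is continuous and vanishes at $t=0$ and $t=1$, there is $\tilde R\in C_c^\infty((0,1)\times\R^d)$, supported in the $\epsilon/2$-neighborhood of $\supp u$, with $|R-\tilde R|\le\kappa$. Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. Then $g:=\vartheta(|\tilde R|/\kappa)\tilde R$ is smooth and $|R-g|\le4\kappa$.

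\smallskip\noindent\emph{The perturbation.}
For $j\in\Z^d$ put $R_j(t):=\tilde R(t,\ell j)$ and $\vartheta_j:=\vartheta(|R_j|/\kappa)$. On the open set of times where $|R_j|>\kappa$, define $\mu_j(t)>0$ and $\omega_j(t)\in\mathbb S^1$ by
\begin{equation}\label{tuning}
\omega_j\mu_j^{-\gamma}Q=\ell^dR_j .
\end{equation}
Let $\tau_j$ be a primitive of $\mu_j^2$ on this set. Uniformly in $j$ and $t$, we have
\[
\Lambda_j:=\ell\mu_j\to\infty,\qquad |\dot\vartheta_j|+|\dot\omega_j|+|\dot\mu_j/\mu_j|=O(1),
\]
the first because $\gamma<d$. Define
\[
U_j(t,x):=\omega_j\mu_j^{\frac2{p-1}}\,\beta\Big(\frac x\ell-j\Big)\,W\big(\tau_j,\mu_j(x-\ell j)\big),\qquad z_P:=\sum_j\vartheta_jU_j .
\]
At each time, $U_j$ is a rescaled copy of $W_{\Lambda_j}$. The summands of $z_P$, extended by zero, are smooth and have disjoint supports.

Let $\Psi:=\sum_j\psi(\cdot-j)$. This periodic function has mean one, so $\Psi-1=\Delta\phi$ for a smooth periodic $\phi$. We set
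\[
z_C:=\ell^2g\,\phi(x/\ell),\qquad z:=z_P+z_C .
\]
For small $\ell$, the function $z$ has the required support.

\smallskip\noindent\emph{Estimates on the perturbation.}
Comparison with Riemann sums gives
\begin{equation}\label{riemann}
\ell^d\sum_j|R_j(t)|\le\eta+\kappa|\Omega|+O(\ell).
\end{equation}
For $0\le s<1$, the squared $\dot H^s$ norm of a sum of disjointly supported functions is at most twice the sum of their squared norms. Indeed, for $s>0$ at most two of them contribute at each point of the Gagliardo double integral. Thus \eqref{norms} and \eqref{tuning} give
\begin{equation}\label{zP}
\|z_P(t)\|_{L^p}^p+\|z_P(t)\|_{\dot H^s}^2\lesssim\ell^d\sum_j|R_j(t)| .
\end{equation}
They also give
\begin{equation}\label{L1}
\|U_j(t)\|_{L^1}\lesssim\mu_j^{\frac2{p-1}-d}\Lambda_j^2=\mu_j^{-\gamma}\ell^2=O(\ell^{d+2}).
\end{equation}
Hence $\|z_P\|_{C_tL^1_x}=O(\ell^2)$. By interpolation with \eqref{zP},
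\begin{equation}\label{small}
\|z_P\|_{C_tL^{\tilde q}_x}=o(1)\qquad\text{for every }\tilde q\in[1,p).
\end{equation}
The $L^2$ norm of $z_P$ is covered by \eqref{small} if $p>2$, and by \eqref{zP} if $p=2$. Finally, $|z_C|+|\nabla z_C|=O(\ell)$. Together with \eqref{riemann}, these bounds give the stated estimates on $z$ when $\kappa$ and $\ell$ are small.

\smallskip\noindent\emph{Estimates on the new error.}
Since $\dot\tau_j=\mu_j^2$,
\[
\cN(\vartheta_jU_j)=\vartheta_j\omega_j\mu_j^{\frac{2p}{p-1}}\,\cN(W_\Lambda)\big(\tau_j,\mu_j(x-\ell j)\big)\Big|_{\Lambda=\Lambda_j}+(\vartheta_j-\vartheta_j^p)f(U_j)+E_j .
\]
Here $E_j$ collects the terms containing $\dot\vartheta_j$, $\dot\omega_j$ or $\dot\mu_j$. By the second bound in \eqref{norms}, its $L^1$ norm is $O(\ell^{d+2})$, exactly as in \eqref{L1}. The middle term vanishes unless $|R_j|\le3\kappa$, so its $L^1$ norm is $\lesssim\kappa\ell^d$. By \eqref{trunc} and \eqref{tuning}, the first term equals $-g(t,\ell j)\psi(x/\ell-j)$, with an error of at most $\ell^d|R_j|/4$ in $L^1$. We sum over $j$, using \eqref{riemann} and the disjointness of the supports. For a constant $C=C(d,p)$ we get
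\[
\big\|\cN(z_P)+g\,\Psi(x/\ell)\big\|_{C_tL^1_x}\le\frac\eta4+C\kappa|\Omega|+O(\ell).
\]
On the other hand, $\cL z_C=g\,\Psi(x/\ell)-g+O(\ell)$ uniformly. Now write
\[
\cN(u+z)=R+\cN(z_P)+\cL z_C-\big[f(u+z_C+z_P)-f(u)-f(z_P)\big].
\]
Since $u$ is bounded and $z_C\to0$ uniformly, \eqref{cross} and \eqref{small} show that the bracket is $o(1)$ in $C_tL^1_x$. Therefore
\[
\|\cN(u+z)\|_{C_tL^1_x}\le\frac\eta4+(C+4)\kappa|\Omega|+o(1)\le\frac\eta2 ,
\]
if we choose $\kappa$ and then $\ell$ small enough. As $z\in C_c^\infty((0,1)\times\R^d)$, the new error is continuous and vanishes at $t=0$ and $t=1$. So $u+z\in\mathscr A(\eta/2)$.
\end{proof}

\begin{rmk}\label{rmk_focusing}
The last proof uses \eqref{range} only through Proposition \ref{prop_block} and the inequalities $p\ge2$ and $p>\frac d{d-2}$. Let $\sigma=-1$ and $p=\frac{d+2}{d-2}$. The Aubin--Talenti solution $W=\big(1+\frac{|x|^2}{d(d-2)}\big)^{-(d-2)/2}$ is then a building block of nonzero charge with $\cN(W)=0$. Hence Theorem \ref{thm_main} also holds for the focusing energy-critical equation when $d\in\{4,5,6\}$.
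\end{rmk}

\end{document}
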